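# The Optimal Number of Colors for Randomized Online Edge Coloring

Claude

*Autonomous unpublished manuscript*

**Abstract.** The edges of a simple $n$-vertex graph of maximum degree $\Delta$ arrive in adversarial order and must be colored on arrival. We show that, for large $\Delta$ and all $n\ge 6\Delta^2$, the optimal number of colors for a randomized algorithm is

$$\Delta+\Theta\Big(\min\big\{\Delta,\ \sqrt{\Delta\log\Delta}+(\Delta\log n)^{1/3}\big\}\Big).$$

Both the upper and the lower bound are new. For large degrees, the additive term was previously known only to lie between $\Omega(\sqrt\Delta)$ and $\tilde O(\Delta^{3/4})$. We also determine the optimal loss in rounding a fractional matching with small values online.

## 1. Introduction

The edges of a simple graph with $n$ vertices and maximum degree at most $\Delta$ arrive one at a time. The algorithm knows $n$ and $\Delta$. It must color each edge immediately and irrevocably, giving adjacent edges different colors. The graph and its order are fixed in advance by an oblivious adversary.

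Let $q(n,\Delta)$ be the least $q$ such that some randomized algorithm uses at most $\Delta+q$ colors with probability at least $1/2$ on every input. Offline, one extra color suffices by Vizing's theorem. We determine how many are needed online.

### Previous results

Bar-Noy, Motwani and Naor [1] showed that the greedy bound $2\Delta-1$ is optimal when $\Delta=O(\sqrt{\log n})$. They conjectured that $q=o(\Delta)$ when $\Delta=\omega(\log n)$.

In that range, Cohen, Peng and Wajc [2] proved the conjecture for one-sided vertex arrivals in bipartite graphs. Saberi and Wajc [3] obtained $(1.9+o(1))\Delta$ colors for general vertex arrivals and asked for the best achievable bound, including under edge arrivals. Kulkarni, Liu, Sah, Sawhney and Tarnawski [4] obtained $(\frac e{e-1}+o(1))\Delta$ colors for edge arrivals.

The best previous bounds are as follows.

* Blikstad, Svensson, Vintan and Wajc [5] proved the conjecture, with
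$$q=O\big(\Delta^{3/4}\log^{1/2}\Delta+\Delta^{2/3}\log^{1/3}n\big).$$
* The same authors [6] showed that $q=o(\Delta)$ already for $\Delta=\omega(\sqrt{\log n})$. They also gave a deterministic algorithm with $O(\Delta^{15/16}\log^{1/16}n)$ extra colors.
* The lower bounds are $q=\Omega(\sqrt\Delta)$ [2, 7] and $q=\Omega(\min\{\Delta,\sqrt{\log n}\})$ [1].

### New results

**Theorem 1.** Let $\Phi=\min\{\Delta,\ \sqrt{\Delta\ln\Delta}+(\Delta\ln n)^{1/3}\}$.

**(a)** For all $n>\Delta\ge2$, there is a randomized online algorithm that always outputs a proper edge coloring and uses $\Delta+O(\Phi)$ colors with probability at least $1-1/n$.

**(b)** If $\Delta$ is sufficiently large and $n\ge6\Delta^2$, then $q(n,\Delta)=\Omega(\Phi)$, even for bipartite graphs.

For $\Delta\ge\ln^2n$ we have $\Phi=\Theta(\sqrt{\Delta\ln\Delta})$, so the logarithmic factor is necessary. The term $(\Delta\ln n)^{1/3}$ reaches $\Delta$ at $\Delta=\sqrt{\ln n}$, which recovers the threshold of [1, 6].

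The main ingredient is a rounding theorem. Each edge arrives with a value $x_e\in[0,\mu]$. The *load* of a vertex is the sum of the values of its edges, and all loads are at most 1. The algorithm must decide on arrival whether to add each edge to a matching $M$.

**Theorem 2.** There are absolute constants $C,c>0$ with the following properties.

**(a)** For $0<\mu\le1/2$, an online algorithm achieves $\Pr[e\in M]\ge\big(1-C\sqrt{\mu\ln(1/\mu)}\big)x_e$ for every edge of every simple graph.

**(b)** For sufficiently small $\mu$, no online algorithm achieves this with $c$ in place of $C$, even on bipartite graphs.

For uniform values $\mu=1/\Delta$, the best previous loss was $O(\mu^{1/4}\log^{1/2}(1/\mu))$ [5].

### Ideas and credit

From [5] we take the idea of giving each vertex a random budget whose reciprocal, set to zero when the vertex is used, is a martingale. In [5] the fluctuations of the budgets accumulate. We instead split each budget into a deterministic floor and a random surplus of typical size $h$. Each vertex adjusts its spending so that, under a change of measure, its surplus is exactly stationary.

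The adjustment made by $v$ on an edge $uv$ costs $u$ an amount that depends only on the floor of $u$. These costs form a harmonic sum of order $(\mu/h)\ln(1/\mu)$. Balancing this against $h$ gives Theorem 2(a).

We also use random bipartitions, due to Karloff and Shmoys [8] and used online in [3], and the repeated removal of matchings from [2]. Randomly reserved colors are a device from offline list coloring; see [9]. The $(\Delta\log n)^{1/3}$ lower bound builds on the star construction of [1].

**Conventions.** All implicit constants are absolute. We use the Chernoff bounds $\Pr[Z>(1+\varepsilon)N]\le e^{-\varepsilon^2N/3}$ and $\Pr[Z<\mathbb EZ-\varepsilon N]\le e^{-\varepsilon^2N/2}$, for $0<\varepsilon<1$ and a sum $Z$ of independent Bernoulli variables with $\mathbb EZ\le N$.

## 2. Online rounding

Fix $0<\mu\le10^{-4}$ and put $h=\sqrt{\mu\ln(1/\mu)}$. Then $4\mu\le h^2$ and $h\le1/30$. Edges of value zero are ignored.

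**Proposition 3.** Suppose the graph is bipartite, all values are at most $\mu$, and all loads are at most $1-4h$. Then the algorithm of Section 2.2 satisfies $x_e\le\Pr[e\in M]\le2x_e$ for every edge $e$.

### 2.1 A stationary spending rule

Let $\nu$ be the probability distribution with density $f(t)=te^{-t/h}/h^2$ for $t>0$, and $f(t)=0$ otherwise. Let $F$ be its distribution function. Its first two moments are $2h$ and $6h^2$.

**Lemma 4.** Let $0<\pi<1$ and $J>0$, and define $s$ by $1-e^{-s/h}=\pi(1-e^{-J/h})$.

**(a)** We have $\pi J\big(1-\frac J{2h}\big)\le s\le\pi J$.

**(b)** There is a function $\sigma:(0,\infty)\to[s,J]$, with $t+s-\sigma(t)>0$, such that for independent $T\sim\nu$ and $A\sim\mathrm{Bernoulli}(\pi)$,
$$T+s-A\sigma(T)\sim\nu .$$
In particular, $\pi\int\sigma\,d\nu=s$.

**(c)** This function satisfies $1-\sigma(t)/J\le J(1/t+2/h)$.

*Proof.* (a) We have $s\ge h(1-e^{-s/h})=\pi h(1-e^{-J/h})\ge\pi J(1-\frac J{2h})$. The upper bound follows from concavity of $t\mapsto1-e^{-t/h}$.

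(b) Define
$$G(z)=\frac{F(z+s)-(1-\pi)F(z)}{\pi}.$$
The function $f(t)e^{t/h}$ is nondecreasing on $\mathbb R$, so $f(z+s)\ge e^{-s/h}f(z)$. Also $e^{-s/h}>1-\pi$. Hence $G$ is an increasing bijection from $(-s,\infty)$ to $(0,1)$.

For $t>0$, put $z=G^{-1}(F(t))$ and $\sigma(t)=t-z$. Then $t+s-\sigma(t)=z+s>0$. The variable $T-A\sigma(T)$ has distribution function $(1-\pi)F+\pi G=F(\cdot+s)$, which proves stationarity.

The equation defining $z$ can be written as
$$F(z+s)-F(z)=\pi\big(F(t)-F(z)\big).\tag{1}$$
Since $\pi<1$, this gives $\sigma(t)\ge s$. Monotonicity of $f(t)e^{t/h}$ also gives
$$\frac{F(z+s)-F(z)}{1-e^{-s/h}}\le\frac{F(z+J)-F(z)}{1-e^{-J/h}}.$$
Indeed, the two sides are $h$ times the averages of $f(z+w)e^{w/h}$, with weight $e^{-w/h}$, over $[0,s]$ and $[0,J]$. Together with (1), this gives $F(t)\le F(z+J)$, so $\sigma(t)\le J$.

(c) The claim is trivial if $t\le J$. Otherwise $z\ge t-J>0$, and on $[z,t]$ the ratio $\min f/\max f$ is at least $(1-J/t)e^{-J/h}$. By (1) and (a),
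$$\frac{\sigma(t)}J\ge\frac s{\pi J}\Big(1-\frac Jt\Big)e^{-J/h}\ge1-\frac J{2h}-\frac Jt-\frac Jh.\qquad\blacksquare$$

### 2.2 The algorithm

Each vertex $v$ is *alive* or *dead*. It has a *floor* $r_v$, a *surplus* $T_v>0$, and a *weight*
$$W_v=\frac{\mathbf 1[v\text{ is alive}]}{r_v+T_v}.$$
Initially all vertices are alive, $r_v=1-2h$, and the surpluses are independent with density $(1-2h+t)f(t)$. This is a probability density because $\nu$ has mean $2h$. Thus, initially,
$$\mathbb E[W_v\varphi(T_v)]=\int\varphi\,d\nu\qquad\text{for all measurable }\varphi\ge0.\tag{2}$$

When an edge $e=uv$ of value $x$ arrives, do the following.

1. For a parameter $y>0$, let $s_u,\sigma_u$ be given by Lemma 4 with $(\pi,J)=(r_v,\,y/r_v)$. Let $s_v,\sigma_v$ be given by Lemma 4 with $(\pi,J)=(r_u,\,y/r_u)$. Choose the least $y\in[x,2x]$ with
$$s_u+s_v-y=x.\tag{3}$$
2. Draw independent bits $A_u,A_v$ with means $r_uW_u$ and $r_vW_v$.
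3. If $A_u=A_v=1$, draw one uniform $\xi\in[0,1]$. Vertex $u$ dies if $\xi\le\sigma_u(T_u)/r_u$, and $v$ dies if $\xi\le\sigma_v(T_v)/r_v$. If both die, add $e$ to $M$.
4. Whether or not $u$ is alive, set $r_u\leftarrow r_u-s_u$ and $T_u\leftarrow T_u+s_u-A_v\sigma_u(T_u)$. Update $v$ symmetrically.

A dead vertex always draws the bit 0, so $M$ is a matching. The floors and the parameters in step 1 depend only on the input, not on the random choices. Both thresholds in step 3 are at most
$$p:=\frac y{r_ur_v}.$$
Define also $\gamma_{u,e}=y^2/(hr_u)$, using the floor just before $e$ arrives.

**Lemma 5.** The number $y$ in step 1 exists, all floors stay at least $h$, and $p\le1/2$. Moreover, $s_u\ge x$, $\gamma_{u,e}\le h^2$, and $\sum_{e\ni u}\gamma_{u,e}\le2h$.

*Proof.* Suppose all floors are at least $h$ before $e$ arrives. Lemma 4(a) gives
$$0\le y-s_v\le\frac{y^2}{2hr_u},\qquad 0\le y-s_u\le\frac{y^2}{2hr_v}.$$
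So the continuous function $s_u+s_v-y$ is at most $x$ at $y=x$, and at least $2x-4x^2/h^2\ge x$ at $y=2x$. Hence $y$ exists. We get $p\le2\mu/h^2\le1/2$ and $\gamma_{u,e}\le4\mu^2/h^2\le h^2$. By (3),
$$x\le s_u=x+(y-s_v)\le x+\gamma_{u,e}/2 .$$

The new floor $r'$ of $u$ satisfies $r'\ge h-2\mu\ge\sqrt\mu$. Sum over the edges at $u$ so far, including $e$. Using $y^2\le4\mu s_u$ and $s_u/r_u\le\ln\frac{r_u}{r_u-s_u}$, we obtain
$$\sum\gamma_{u,e}\le\frac{4\mu}h\sum\frac{s_u}{r_u}\le\frac{4\mu}h\ln\frac1{r'}\le2h .$$
Therefore $r'\ge(1-2h)-(1-4h)-h=h$, completing the induction. ∎

### 2.3 Analysis

Let $W_u'$ be the weight of $u$ just after the edge $uv$ is processed. Then
$$\mathbb E[A_v\mid\text{past}]=r_vW_v,\qquad \mathbb E[W_u'\mid\text{past},A_v]=W_u,\qquad W_u'\le2W_u.\tag{4}$$
To check the last two statements, suppose $u$ is alive and put $B=r_u+T_u$. If $A_v=0$, then $u$ survives and $B$ is unchanged. If $A_v=1$, then $u$ dies with probability $\sigma_u(T_u)/B$, and $B$ decreases by $\sigma_u(T_u)\le pr_u\le B/2$.

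**Lemma 6.** Let $\varphi\ge0$ be measurable. At every time, $\mathbb E[W_u\varphi(T_u)]=\int\varphi\,d\nu$. Just before an edge $uv$ arrives, we also have $\mathbb E[W_uW_v\varphi(T_u)]=\int\varphi\,d\nu$.

*Proof.* We prove the second statement. For the first, omit the factor $W_v$ throughout.

Let $uv_1,\dots,uv_k$ be the earlier edges at $u$. Let $A_i$ be the bit drawn by $v_i$ on the edge $uv_i$, and let $\pi_i$ be the floor of $v_i$ at that moment. Define a process $Y_i$ that equals $W_{v_i}$ before $uv_i$ arrives and equals $A_i/\pi_i$ afterwards. Let $T_u^0$ be the initial surplus of $u$.

For $S\subseteq\{1,\dots,k\}$ and bounded measurable $\psi\ge0$, consider
$$\psi(T_u^0)\,W_uW_v\prod_{i\in S}Y_i .$$
This is a martingale until $uv$ arrives, by (4) and the following two observations.

* The vertices $v,v_1,\dots,v_k$ are distinct and lie on one side of the bipartition. So an edge not containing $u$ changes at most one factor, and preserves its conditional mean.
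* The edge $uv_i$ changes only $W_u$ and $Y_i$. It preserves the conditional means of both $W_u$ and $W_uY_i$.

By (2) and initial independence, the martingale has mean $\int\psi\,d\nu$.

Now consider the probability measure with density $W_uW_v$, evaluated just before $uv$. The identities just proved, for all $S$ and $\psi$, say that under this measure $T_u^0,A_1,\dots,A_k$ are independent, with $T_u^0\sim\nu$ and $A_i\sim\mathrm{Bernoulli}(\pi_i)$. The current surplus $T_u$ is obtained from these variables by $k$ applications of the update in Lemma 4(b). It therefore has law $\nu$ under this measure. ∎

*Proof of Proposition 3.* Put $\alpha_u=\sigma_u(T_u)/r_u$ and $\alpha_v=\sigma_v(T_v)/r_v$. Then
$$\Pr[e\in M]=r_ur_v\,\mathbb E\big[W_uW_v\min\{\alpha_u,\alpha_v\}\big].$$
Since $\alpha_u,\alpha_v\le p$, we have $\alpha_u+\alpha_v-p\le\min\{\alpha_u,\alpha_v\}\le p$. Lemma 6 gives the upper bound $r_ur_vp=y\le2x$. Together with Lemma 4(b) and (3), it also gives
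$$\Pr[e\in M]\ge r_v\int\sigma_u\,d\nu+r_u\int\sigma_v\,d\nu-y=s_u+s_v-y=x.\qquad\blacksquare$$

*Proof of Theorem 2(a).* By enlarging $C$, we may assume $2\mu\le10^{-4}$. We use Proposition 3 with $2\mu$ in place of $\mu$, so now $h^2=2\mu\ln\frac1{2\mu}$.

Put each vertex on a uniformly random side, and give each crossing edge the value $x_e'=2(1-6h)x_e$. Discard an edge if it would raise a load above $1-4h$. Pass the other crossing edges to the algorithm.

Condition on $e$ crossing. At either endpoint, the total value of the other crossing edges is a sum of independent variables with mean at most $1-6h$. The squares of their ranges sum to at most $4\mu$. By Hoeffding's inequality, this total exceeds $1-5h$ with probability at most $e^{-h^2/(2\mu)}=2\mu$. Since $x_e'\le h$, the edge is discarded with probability at most $4\mu$. Thus $\Pr[e\in M]\ge(1-4\mu)(1-6h)x_e$. ∎

## 3. Few vertices are unmatched together

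To get the right dependence on $n$, we need to bound the probability that many vertices are unmatched at once. We start with two.

**Lemma 7.** In the setting of Proposition 3, let $u\ne u'$ have loads at least $1-\varepsilon$, where $\varepsilon\le1$. Then both are unmatched with probability $O(\varepsilon^{4/3})$.

*Proof.* The load bound implies $h\le\varepsilon$. Put $\eta=\varepsilon^{1/3}$.

Vertex $u$ can fail to be matched in two ways: it dies alone at an edge $uv$, or it survives to the end. Call the first kind of failure *exceptional* if $T_v<\eta h$ just before $uv$. Call the second kind exceptional if $T_u>h/\eta$ at the end. All other failures are *ordinary*. Use the same terms for $u'$.

*Exceptional failures.* Given the past, the probability that $u$ dies alone at $e=uv$ is at most
$$r_ur_vW_uW_v\Big(p-\frac{\sigma_v(T_v)}{r_v}\Big)\le\gamma_{u,e}\Big(\frac h{T_v}+2\Big)W_uW_v,\tag{5}$$
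by Lemma 4(c). We have $\int_0^{\eta h}(h/t+2)\,d\nu(t)\le2\eta$. So Lemmas 5 and 6 bound the total probability of an exceptional death of $u$ by $4h\eta$.

The final floor of $u$ is at most $\varepsilon$, because $s_u\ge x$ on every edge. By Lemma 6, an exceptional survival has probability
$$\int_{h/\eta}^\infty(r_u+t)\,d\nu(t)\le\frac\eta h\int t(r_u+t)\,d\nu(t)\le\eta(2\varepsilon+6h).$$
Hence exceptional failures of $u$ or $u'$ have total probability $O(\varepsilon\eta)$.

*Ordinary failures.* To treat both kinds together, append a dummy edge at each of $u,u'$, leading to a private vertex of constant weight 1. A dummy edge changes no weights and has $\gamma=\varepsilon$. Regard survival as failure at the dummy edge. For every edge $e=uv$, real or dummy, the conditional probability of an ordinary failure of $u$ at $e$ is then at most
$$(3\gamma_{u,e}/\eta)\,W_uW_v.\tag{6}$$
For real edges this follows from (5). For the dummy edge it follows from $r_u+T_u\le3\varepsilon/\eta$. The same bound holds for $u'$.

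The two vertices cannot fail at the same edge. By symmetry, suppose $u$ fails at $e=uv$ and $u'$ fails at a later edge $e'=u'v'$. We may assume $v'\ne u$, since no vertex dies at an edge whose other endpoint is already dead.

The product $W_{u'}W_{v'}$ is a martingale until $e'$ arrives, and it grows by a factor of at most 4 at $e$. Applying (6) at $e'$ and then at $e$, the probability of these two ordinary failures is at most
$$\frac{36\,\gamma_{u,e}\gamma_{u',e'}}{\eta^2}\ \mathbb E[W_uW_vW_{u'}W_{v'}],$$
where the weights are taken just before $e$.

A product of the weights of at most four distinct vertices has expectation $O(1)$. Indeed, by (4) it is a martingale except at the edges joining two of these vertices, and each such edge multiplies it by at most 4.

The only possible coincidences among $u,v,u',v'$ are $v=v'$ and $v=u'$. In those cases the expectation is $O(1/h)$, because $W_v\le1/h$.

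By Lemma 5, the sum of $\gamma_{u,e}\gamma_{u',e'}$ over all pairs is $O(\varepsilon^2)$. Over pairs with a coincidence it is $O(\varepsilon h^2)$: if $v=v'$ then $e$ determines the real edge $e'$, and if $v=u'$ then $e$ is the real edge $uu'$. So two ordinary failures have probability $O(\varepsilon^2/\eta^2)$.

The total is $O(\varepsilon\eta+\varepsilon^2/\eta^2)=O(\varepsilon^{4/3})$. ∎

We pass from pairs to larger sets by running independent copies of the algorithm on the parts of a random partition. The following inequality, of Brascamp–Lieb type (compare [10]), handles the dependence between the parts.

**Lemma 8.** Assign the elements of a finite set independently and uniformly to parts $V_1,\dots,V_m$. For positive functions $g_i$,
$$\mathbb E\prod_ig_i(V_i)\le\prod_i\big(\mathbb E\,g_i(V_i)^2\big)^{1/2}.$$

*Proof.* By integrating out one element at a time, it suffices to treat a single element. After scaling, $g_i$ equals $b_i$ if the element lies in $V_i$, and equals 1 otherwise. By Cauchy–Schwarz,
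$$\Big(\frac1m\sum_ib_i\Big)^2\le\Big(\frac1m\sum_i\max\{b_i^2,1\}\Big)\Big(\frac1m\sum_i\min\{b_i^2,1\}\Big)\le\prod_i\Big(1+\frac{b_i^2-1}m\Big).$$
The last step applies $1+\sum z_i\le\prod(1+z_i)$ twice. That inequality holds for numbers $z_i\ge-1$ of a common sign. ∎

**Lemma 9.** There are absolute constants $\varepsilon_0,C_1>0$ with the following property. Let $0<\varepsilon\le\varepsilon_0$, and let $d,k$ be positive integers with $\varepsilon^2d\ge18(k+\ln\frac1\varepsilon)$. Then there is an online algorithm for simple graphs of maximum degree at most $d$ such that:

1. It first *reserves* each vertex independently with probability $\varepsilon$, and then builds a matching that avoids the reserved vertices.
2. If $U$ is any set of at most $k$ vertices, each of final degree at least $(1-\varepsilon)d$, then the number $X$ of unmatched vertices of $U$ satisfies $\mathbb E\,e^{X/24}\le e^{C_1\varepsilon|U|}$.

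*Proof.* Put $\ell=\ln\frac1\varepsilon$, $m=\lceil k/\ell\rceil$ and $N=d/(2m)$. Then $\varepsilon^2N\ge9\ell$. Let $d'=\lfloor(1+2\varepsilon)N\rfloor$ and $\mu=1/d'$. For small enough $\varepsilon_0$ we have $\varepsilon N\ge3$, $\mu\le10^{-4}$ and $h\le\varepsilon\le1/11$.

Assign each vertex a uniform part $V_i$, $1\le i\le m$, and a uniform side, all independently. An edge is *sampled* if its endpoints lie in the same part and on opposite sides. Discard a sampled edge if an endpoint already has $d'$ sampled edges. Give the remaining sampled edges the value $(1-4h)\mu$, and run the algorithm of Proposition 3 independently in each part. Let $M'$ be the resulting matching. Output the edges of $M'$ that have no reserved endpoint.

We claim that for distinct $u,u'\in U$,
$$\Pr[u\text{ unmatched}\mid u\in V_i]=O(\varepsilon),\qquad \Pr[u,u'\text{ unmatched}\mid u,u'\in V_i]=O(\varepsilon^{4/3}).\tag{7}$$

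Under either conditioning, the Chernoff bounds give two facts.

* Vertex $u$ has at least $(1-3\varepsilon)N$ sampled edges, except with probability $\varepsilon^3$.
* Given that an edge $uv$ is sampled, it is discarded with probability at most $2\varepsilon^3$. Here the conditioning affects at most two neighbors of each endpoint, and $d'\ge(1+\varepsilon)N+2$.

By Markov's inequality, except with probability $O(\varepsilon^2)$, vertex $u$ keeps at least $(1-5\varepsilon)N$ edges and so has load at least $1-11\varepsilon$. The same holds for $u'$. Proposition 3 and Lemma 7 now give (7) for $M'$.

Given $M'$, the reservations delete its edges independently, each with probability at most $2\varepsilon$. Also, the edge $uu'$ lies in $M'$ with conditional probability at most $2\mu=O(\varepsilon^2)$. So (7) holds for the output matching as well.

Let $X_i$ count the unmatched vertices of $U\cap V_i$. Considering the cases $X_i\le1$ and $X_i\ge2$ gives
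$$e^{X_i/12}\le1+X_i+\sum_{\{u,u'\}\subseteq U}\mathbf 1[u,u'\in V_i\text{ and both are unmatched}]\;e^{|U\cap V_i|/12}.$$
Since $e^{2/3}\le2$ and $|U|/m\le\ell$,
$$\mathbb E\big[e^{\frac23|U\cap V_i|}\ \big|\ u,u'\in V_i\big]\le4(1+1/m)^{|U|}\le4/\varepsilon .$$
By (7) and Hölder's inequality with exponents $8/7$ and $8$, each term of the sum has expectation $m^{-2}\,O(\varepsilon^{7/6-1/8})$. Therefore
$$\mathbb E\,e^{X_i/12}\le1+\frac{|U|}m\,O\big(\varepsilon+\ell\varepsilon^{25/24}\big)=1+\frac{|U|}m\,O(\varepsilon).$$

Given the partition, the $X_i$ are independent, and the law of $X_i$ depends only on $V_i$. Apply Lemma 8 with $g_i(V_i)=\mathbb E[e^{X_i/24}\mid V_i]$. Jensen's inequality gives $\mathbb E\,g_i^2\le\mathbb E\,e^{X_i/12}$, and the lemma follows. ∎

## 4. The coloring algorithm

The algorithm consists of phases. Each phase lowers the maximum degree by almost as much as the number of colors it uses.

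**Lemma 10.** There are absolute constants $\delta\in(0,1/2]$ and $C_2$ with the following property. Let $a,d$ be positive integers with
$$a\le\frac d{C_2},\qquad\frac{a^2}d\ge C_2\Big(\ln d+\frac{\ln n}a\Big).$$
On $n$-vertex graphs of maximum degree at most $d$, an online algorithm can properly color some of the edges with $\tau=\lfloor\delta d\rfloor$ colors so that, with probability at least $1-2n^{-3}$, the uncolored edges have maximum degree at most $d-\tau+3a$.

*Proof.* Put $\varepsilon=2a/d$, $k=\lceil400\ln n/a\rceil$ and $\delta=\min\{\frac12,\frac1{96C_1}\}$. For large enough $C_2$, we have $\varepsilon\le\varepsilon_0$ and
$$a\ge a^2/d\ge100(k+\ln d).\tag{8}$$

**Tentative colors.** Let $G_0$ be the input graph, and put $D_t=d+a-t$. We maintain graphs $G_t\supseteq H_t$ for $t=0,\dots,\tau$, passing each arriving edge through them in order.

An edge arriving in $G_t$ enters $H_t$ unless an endpoint already has $D_t$ edges in $H_t$. In that case the edge is rejected, and every such endpoint becomes *bad* for the rest of the phase.

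For $t<\tau$, run an independent copy of Lemma 9 on $H_t$, with parameters $\varepsilon,D_t,k$. Its hypothesis follows from (8) and $D_t\ge d/2$. Edges in its matching $M_t$ get *tentative color* $t$. The other edges of $H_t$ form $G_{t+1}$. We say that color $t$ is *reserved at* $v$ if this copy reserves $v$.

**Actual colors.** After an edge has passed through this process, apply one of two rules. They do not affect the tentative process.

1. If neither endpoint is currently bad, give the edge its tentative color, if it has one.
2. Otherwise, give it any color that is unused at both endpoints and reserved at each endpoint that is not bad, if such a color exists.

Here "unused" refers to actual colors. Rule 2 clearly creates no conflict. When rule 1 assigns color $t$, every color already present at an endpoint is either another edge's tentative color or is reserved there. Neither can equal $t$. So the coloring is proper.

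**Few bad neighbors.** Let $I_t(u)$ indicate that $u$ has final degree at least $d-t$ in $H_t$ and is unmatched in $M_t$. By induction, the final degrees satisfy
$$\deg_{G_t}(u)\le d-t+\sum_{j<t}I_j(u).$$
Indeed, if $I_t(u)=0$, then either $u$ loses an edge to $M_t$, or its degree in $H_t$ is already at most $d-t-1$. A bad vertex has $\deg_{G_t}(u)>D_t$ for some $t$, and hence $\sum_tI_t(u)>a$.

Fix a set $U$ of $k$ vertices. Given the randomness of the earlier copies, $H_t$ is a fixed input. Also $d-t\ge(1-\varepsilon)D_t$. Applying Lemma 9 successively, to the vertices of $U$ with degree at least $d-t$ in $H_t$, gives
$$\mathbb E\exp\Big(\frac1{24}\sum_{t<\tau}\sum_{u\in U}I_t(u)\Big)\le e^{C_1\varepsilon k\tau}\le e^{ka/48}.$$
So all vertices of $U$ become bad with probability at most $e^{-ka/48}$. At most $nd^k$ such sets lie inside a neighborhood. By (8), the following holds except with probability $ne^{-ka/100}\le n^{-3}$:

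> **(A)** Every vertex has fewer than $k$ neighbors that ever become bad.

**Enough reserved colors.** Fix a set $B$ of $a$ neighbors of one vertex and a set $S$ of $a$ colors. The number of pairs $(v,t)\in B\times S$ with $t$ reserved at $v$ is binomial, with mean $2a^3/d\ge200a(k+\ln d)$. It is less than $ka$ with probability at most $e^{-25a(k+\ln d)}$. There are at most $nd^{2a}$ choices of $(B,S)$. So the following also holds except with probability $n^{-3}$:

> **(B)** Every such $B\times S$ contains at least $ka$ reserved pairs.

**The uncolored degree.** Assume (A) and (B), and fix a vertex $u$. If fewer than $a$ colors are unused at $u$ at the end, its uncolored degree is at most $d-\tau+a$.

Otherwise, fix a set $S$ of $a$ colors never used at $u$. The uncolored edges $uv$ are of three types.

* *Vertex $v$ becomes bad at some time.* There are fewer than $k\le a$ such edges.
* *Vertex $v$ is never bad, and rule 1 applied.* Such an edge was neither rejected nor tentatively colored, so it lies in $H_\tau$. There are at most $d+a-\tau$ such edges.
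* *Vertex $v$ is never bad, and rule 2 applied.* Then every color of $S$ reserved at $v$ was already used at $v$. But $v$ uses its reserved colors only on edges to bad neighbors. By (A), fewer than $k$ colors of $S$ are reserved at $v$. By (B), there are fewer than $a$ such edges.

The total is at most $d-\tau+3a$. ∎

*Proof of Theorem 1(a).* Let $Q=C_3\big(\sqrt{\Delta\ln\Delta}+(\Delta\ln n)^{1/3}\big)$ for a large constant $C_3$, and let $C_4=\max\{2C_2,14/\delta\}$. If $\Delta<C_4Q$, the greedy algorithm suffices.

Otherwise put $d_0=\Delta$. As long as $d_j\ge C_4Q$, define
$$a_j=\big\lceil Q(d_j/\Delta)^{1/3}\big\rceil,\qquad \tau_j=\lfloor\delta d_j\rfloor,\qquad d_{j+1}=d_j-\tau_j+3a_j .$$
Then $a_j\le2Q\le d_j/C_2$ and $d_{j+1}\le(1-\delta/2)d_j$. Summing a geometric series gives $\sum_ja_j=O(Q)$. Moreover,
$$a_j^2/d_j\ge Q^2/\Delta\ge C_3^2\ln\Delta,\qquad a_j^3/d_j\ge Q^3/\Delta\ge C_3^3\ln n .$$
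So Lemma 10 applies to every pair $(a_j,d_j)$.

Run these phases with disjoint palettes and independent randomness. An edge left uncolored by one phase is passed immediately to the next. Edges left by the last phase are colored greedily with new colors. An edge that would violate a phase's degree bound is also sent to this greedy stage, so the coloring is always proper.

There are fewer than $n$ phases, so all succeed with probability at least $1-2n^{-2}\ge1-1/n$. In that case the greedy stage uses at most $2C_4Q$ colors. The phases use $\sum_j\tau_j\le\Delta+3\sum_ja_j=\Delta+O(Q)$ colors. ∎

## 5. The lower bound $\sqrt{\Delta\log\Delta}$

**Proposition 11.** Let $\Delta$ be sufficiently large. Suppose an online algorithm matches each edge with probability at least $(1-\varepsilon)/\Delta$, on every bipartite graph with at most $6\Delta$ vertices and maximum degree at most $\Delta$. Then $\varepsilon=\Omega\big(\sqrt{\ln\Delta/\Delta}\big)$.

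The idea is that edges between two equal-sized sets cannot change the difference between their numbers of unmatched vertices. We make this difference accumulate noise over $\Omega(\log\Delta)$ scales.

We may assume $\varepsilon\le\Delta^{-0.4}$. Call a vertex *free* if it is currently unmatched, and let $\rho(U)$ be the fraction of a set $U$ that is free. A vertex of current degree $\Delta-b$ is free with probability at most $\varepsilon+b/\Delta$. In this section, $o(1)$ refers to $\Delta\to\infty$.

**Lemma 12.** Consider a fixed bipartite input with at most $4\Delta$ vertices and maximum degree at most $\Delta$. Let $U$ be a set of $m$ vertices on one side, each of degree $\Delta-b$, where $m,b\in[\Delta^{0.7},\Delta^{0.9}]$. With probability $1-o(1)$,
$$\frac b{4\Delta}\le\rho(U)\le\frac12 .$$

*Proof.* The upper bound follows from Markov's inequality.

For the lower bound, consider the following continuation of the input. Present a new copy of $K_{\Delta,\Delta-m}$, and let $P$ be its side of size $\Delta$. At least $m$ vertices of $P$ remain free. Choose a uniformly random $b$-subset $P'\subseteq P$ and present all edges between $P'$ and $U$. This is a legal input, and the vertices of $P'$ end with degree $\Delta$. So the expected number of them left free is at most $\varepsilon b$.

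Before these last edges arrive, the number of free vertices in $P'$ is hypergeometric, given the matching so far. Its mean is at least $bm/\Delta\ge\Delta^{0.4}$, and its variance is at most its mean. It is therefore at least $bm/(2\Delta)$ with probability $1-o(1)$.

If this happens and $\rho(U)<b/(4\Delta)$, then at least $bm/(4\Delta)$ vertices of $P'$ stay free. By Markov's inequality, that has probability at most $4\varepsilon\Delta/m=o(1)$. ∎

*Proof of Proposition 11.* Let $m_0$ be the largest power of 4 not exceeding $\Delta$. Put $m_j=m_0/4^j$ and $b_j=(2m_j+1)/3$. These are integers as long as $m_j\ge1$, and $b_{j+1}=b_j-m_j/2$.

We maintain sets $L_j,R_j$ of size $m_j$ on opposite sides. There are no edges between them, and all their vertices have degree $\Delta-b_j$. To start, join each of $L_0,R_0$ completely to its own set of $\Delta-b_0$ new vertices. This uses at most $4\Delta$ vertices.

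While $m_j>1$, stage $j$ has three steps.

1. Split $L_j=L^0\cup L^1$ and $R_j=R^0\cup R^1$ into equal halves in a fixed way. Present all edges of $L^0\times R^1$ and $L^1\times R^0$.
2. Choose $i\in\{0,1\}$ uniformly, and replace the current pair of sets by $(L^i,R^i)$.
3. Replace this pair by independent, uniformly random halves $L_{j+1}\subset L^i$ and $R_{j+1}\subset R^i$.

These choices are independent of the algorithm, so the adversary is oblivious.

Let $Z_t$ be the value of $\rho(L)-\rho(R)$ for the current pair $(L,R)$ after $t$ steps. Step 1 does not change it, because each new matched edge uses one vertex from each set. Steps 2 and 3 preserve its conditional mean. Thus $(Z_t)$ is a martingale.

The final pair consists of two vertices of degree $\Delta-1$. Hence, for every $t$,
$$\mathbb E|Z_t|\le\mathbb E|Z_{\rm end}|\le\eta:=2(\varepsilon+1/\Delta).\tag{9}$$

Consider step 3 of a stage in which $m=m_j/2$ and $b=b_{j+1}=(m+1)/3$ both lie in $[\Delta^{0.7},\Delta^{0.9}]$. There are $\Omega(\ln\Delta)$ such stages. Condition on the adversary's earlier choices. By Lemma 12, with probability $1-o(1)$ we have $m/(12\Delta)\le\rho(L^i)\le1/2$.

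In that event, the number of free vertices in $L_{j+1}$ is hypergeometric with variance at least $m\rho(L^i)/8\ge m^2/(96\Delta)$. A hypergeometric variable is a sum of independent Bernoulli variables [11], so it is asymptotically normal when its variance tends to infinity, as it does here. The change $\rho(L_{j+1})-\rho(L^i)$ has standard deviation at least $1/(5\sqrt\Delta)$. Its absolute value is therefore at least $1/(10\sqrt\Delta)$ with probability at least $1/2$.

The change on the right side is conditionally independent of this one. It is symmetric about zero, because the complement of a random half is a random half. So at each of these steps,
$$\Pr\Big[|Z_{t+1}-Z_t|\ge\frac1{10\sqrt\Delta}\Big]\ge\frac14-o(1)\ge\frac15.\tag{10}$$

We finish with a direct form of Burkholder's weak-type square function estimate [12]. Put $\lambda=20\eta$. Define the convex function $\phi(z)=z^2$ for $|z|\le\lambda$, and $\phi(z)=2\lambda|z|-\lambda^2$ otherwise. The quantity
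$$\phi(Z_{t+1})-\phi(Z_t)-\phi'(Z_t)(Z_{t+1}-Z_t)$$
is nonnegative and has expectation $\mathbb E\phi(Z_{t+1})-\mathbb E\phi(Z_t)$. It equals $(Z_{t+1}-Z_t)^2$ when $|Z_t|,|Z_{t+1}|\le\lambda$. By (9), the latter event has probability at least $9/10$.

Thus $\mathbb E\phi(Z_t)$ never decreases, and each step satisfying (10) increases it by at least $1/(1000\Delta)$. Since $0\le\phi(z)\le2\lambda|z|$,
$$\Omega\Big(\frac{\ln\Delta}\Delta\Big)\le\mathbb E\phi(Z_{\rm end})\le2\lambda\eta=40\eta^2 .$$
The proposition follows. ∎

Taking $\Delta=\lceil1/\mu\rceil$ and $x_e=1/\Delta$ proves **Theorem 2(b)**.

**Corollary 13.** For large $\Delta$ and $n\ge6\Delta^2$, we have $q(n,\Delta)=\Omega(\sqrt{\Delta\ln\Delta})$, even for bipartite graphs.

*Proof.* Let $K=\Delta+\lfloor c'\sqrt{\Delta\ln\Delta}\rfloor$ for a small constant $c'>0$. Number the colors in order of first use, and say that an algorithm *fails* if it uses more than $K$ colors.

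Suppose a randomized algorithm fails with probability at most $1/\Delta$ on every bipartite input with $6\Delta$ vertices. Selecting a uniformly random color in $\{1,\dots,K\}$ gives an online matching that contains each edge with probability at least $(1-1/\Delta)/K$. For small $c'$, this contradicts Proposition 11.

By the minimax theorem for finite games, there is therefore a distribution on these inputs on which every deterministic algorithm fails with probability at least $1/\Delta$. Present $\Delta$ independent samples from it, one after another, on disjoint vertex sets. Every deterministic algorithm then succeeds with probability at most $(1-1/\Delta)^\Delta<1/2$. By averaging, every randomized algorithm succeeds with probability less than $1/2$ on some fixed input. ∎

## 6. The lower bound $(\Delta\log n)^{1/3}$

**Proposition 14.** There is an absolute constant $C_5$ such that, for every integer $Q$ with $\sqrt\Delta\le Q\le\Delta/32$ and every $n\ge\exp(C_5Q^3/\Delta)$, we have $q(n,\Delta)\ge Q$, even for bipartite graphs.

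*Proof.* Consider a deterministic algorithm with a palette of $\Delta+Q-1$ colors. Put
$$m=8Q,\qquad\beta=\tfrac12\,2^{-8Q^2/\Delta},\qquad N=\lceil2m/\beta\rceil .$$
Present a copy of $K_{\Delta,\Delta-m}$, and let $P$ be its side of size $\Delta$. Next present $N$ disjoint stars with $\Delta-1$ edges each. Finally, join a uniformly random vertex of $P$ to a uniformly random set of $m$ star centers. The graph is bipartite and has maximum degree $\Delta$.

Suppose the algorithm has not failed before the final step. Each center then has exactly $Q$ unused colors. Call a color *light* if it is unused at no more than a $2Q/\Delta$ fraction of the centers. At most $\Delta/2$ colors are not light, so at least $\Delta/2$ are light.

Every color is unused at $m$ or more vertices of $P$, since the other side has only $\Delta-m$ vertices. By averaging, some $u\in P$ has a set $\Gamma$ of $m/2=4Q$ unused light colors. On average over the centers, at most $8Q^2/\Delta$ colors of $\Gamma$ are unused.

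Let $S$ be a uniformly random subset of $\Gamma$. Say that a center *blocks* $S$ if every color of $S$ is already used there. By Jensen's inequality, the expected fraction of centers that block $S$ is at least $2^{-8Q^2/\Delta}=2\beta$.

The hypotheses imply $Q\ge32$ and $8Q^2/\Delta\le Q/4$. So Hoeffding's inequality gives $\Pr[|S|<Q]\le e^{-Q/2}\le\beta$. Hence some $S\subseteq\Gamma$ with $|S|\ge Q$ is blocked by at least $\beta N\ge2m$ centers.

With probability at least $(\beta/2)^m/\Delta$, the final step chooses $u$ and $m$ centers that all block $S$. Then all $\Delta$ edges at $u$ must avoid $S$. This leaves at most $\Delta-1$ colors, so the algorithm fails.

Since $Q^3/\Delta\ge Q\ge\sqrt\Delta$, the failure probability is at least $\exp(-O(Q^3/\Delta))$, and the graph has $\exp(O(Q^3/\Delta))$ vertices. Presenting $\exp(O(Q^3/\Delta))$ independent disjoint copies reduces the success probability below $1/2$. Averaging extends this to randomized algorithms. ∎

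*Proof of Theorem 1(b).* Let $Q=\big\lfloor\min\{\Delta/32,\ (\Delta\ln n/C_5)^{1/3}\}\big\rfloor$. If $Q\ge\sqrt\Delta$, combine Proposition 14 with Corollary 13. Otherwise Corollary 13 alone gives the claim. ∎

## 7. What remains open

Theorem 1 concerns randomized algorithms and oblivious adversaries. We do not determine the optimal additive term for deterministic algorithms, and we do not analyze the specific random greedy rule proposed in [1] (see [13] for partial results). Our upper bound covers the vertex arrivals of [3], but our lower bounds use edge arrivals, so that model may admit a smaller additive term.

## References

[1] A. Bar-Noy, R. Motwani, J. Naor. The greedy algorithm is optimal for on-line edge coloring. *Information Processing Letters*, 1992.

[2] I. R. Cohen, B. Peng, D. Wajc. Tight bounds for online edge coloring. FOCS 2019. arXiv:1904.09222.

[3] A. Saberi, D. Wajc. The greedy algorithm is *not* optimal for on-line edge coloring. ICALP 2021. arXiv:2105.06944.

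[4] J. Kulkarni, Y. P. Liu, A. Sah, M. Sawhney, J. Tarnawski. Online edge coloring via tree recurrences and correlation decay. STOC 2022. arXiv:2111.00721.

[5] J. Blikstad, O. Svensson, R. Vintan, D. Wajc. Online edge coloring is (nearly) as easy as offline. STOC 2024. arXiv:2402.18339.

[6] J. Blikstad, O. Svensson, R. Vintan, D. Wajc. Online edge coloring: sharp thresholds. FOCS 2025. arXiv:2507.21560.

[7] I. R. Cohen, D. Wajc. Randomized online matching in regular graphs. SODA 2018.

[8] H. Karloff, D. Shmoys. Efficient parallel algorithms for edge coloring problems. *Journal of Algorithms*, 1987.

[9] M. Molloy, B. Reed. Near-optimal list colorings. *Random Structures & Algorithms*, 2000.

[10] E. Carlen, E. H. Lieb, M. Loss. An inequality of Hadamard type for permanents. *Methods and Applications of Analysis*, 2006.

[11] V. A. Vatutin, V. G. Mikhailov. Limit theorems for the number of empty cells in an equiprobable scheme for group allocation of particles. *Theory of Probability and Its Applications*, 1982.

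[12] D. L. Burkholder. Martingale transforms. *Annals of Mathematical Statistics*, 1966.

[13] A. Dudeja, R. Goswami, M. Saks. Randomized greedy online edge coloring succeeds for dense and randomly-ordered graphs. SODA 2025. arXiv:2406.13000.
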